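# The Sharp Rate of Convergence of the Lattice $\Phi^4_3$ Measure and its Symanzik Expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $\Phi^4_3$ measure is commonly defined, and simulated, as a limit of renormalised lattice spin systems. We determine how fast this limit is approached on the torus, for all values of the coupling constant and the mass. With $a$ the lattice spacing, the law of finitely many Fourier modes converges in total variation at rate $a\log(1/a)$, and this rate is sharp. Moreover, all correlation functions of the Fourier modes have complete asymptotic expansions in powers of $a$ and $\log a$, as predicted by Symanzik. The first correction is a shift of the two parameters, and removing it improves the rate to almost $a^2$. We identify this correction from the linear equation solved by the rescaled error of the effective potential.

## 1. Introduction

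The continuum limit of the three-dimensional lattice $\phi^4$ model has been studied by constructive expansions [Par], correlation inequalities [BFS] and stochastic quantisation [HM, ZZ, GH]. A simulation, however, runs at positive lattice spacing and must be extrapolated, which requires knowing the form of the error.

The accepted answer is due to Symanzik [Sym]. Correlation functions should have an expansion in powers of the spacing and its logarithm, and the leading terms should be removable by tuning the action. For three-dimensional theories the first order tuning was computed in [Mo, AM]. The rigorous results that we know of [Wie, Kel] hold order by order in perturbation theory. The purpose of this paper is to prove the expansion for the $\Phi^4_3$ measure itself.

Let $a=1/N$ with $N$ even, let $\Lambda=(a\mathbb Z/\mathbb Z)^3$ and write $\int f=a^3\sum_{x\in\Lambda}f(x)$. The nearest neighbour Laplacian $-\Delta_a$ has symbol $\omega_a(p)=4a^{-2}\sum_i\sin^2(ap_i/2)$. With $\omega=\omega_1$ and $\mathbb B=(-\pi,\pi]^3$, set
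$$
G=\int_{\mathbb B}\frac{dk}{(2\pi)^3\omega(k)},\qquad 
\xi=\int_{\mathbb R^3}\Big(\frac{\mathbf 1_{\mathbb B}(k)}{\omega(k)^2}-\frac1{|k|^4}\Big)\frac{dk}{(2\pi)^3},\qquad b=\frac{3}{8\pi^2}.
$$
For $\lambda>0$ and $m^2\in\mathbb R$, let $\langle\cdot\rangle_a$ be the expectation under the probability measure on $\mathbb R^\Lambda$ with density proportional to $\exp(\frac12\int\phi\Delta_a\phi-V(\phi))$, where
$$
V(\phi)=\int\Big(\frac\lambda4\phi^4+\frac12\Big(\rho-\frac{3\lambda G}{a}\Big)\phi^2\Big),\qquad \rho=m^2+b\lambda^2\log\frac1a. \tag{1.1}
$$
Write $\hat\phi(p)=\int e^{-ip\cdot x}\phi(x)$ for $p\in2\pi\mathbb Z^3$. An *observable* is a Borel function $F$ of $(\hat\phi(p))_{|p|\le R}$ such that $|F|\le(1+\max_{|p|\le R}|\hat\phi(p)|)^r$, for some $R>0$ and some integer $r\ge0$. This includes all correlation functions at fixed momenta.

The usual way to extract a rate from a convergence proof is to give up regularity. For the dynamical $\Phi^4_3$ model the noise has regularity $-5/2$ and subcriticality ends at $-3$, so at most half a derivative is available.

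Gerencsér, Hsu and Steele [GHS] showed, for the KPZ equation, that such arguments are wasteful. The norm in which approximations are bounded need not be the one in which they are compared. They divide the error by its expected size, write down the linear equation for the quotient, and identify its limit. That the limit is non-zero then proves sharpness.

In our setting, a similar linear equation arises from the Polchinski equation for the effective potential. Dividing the error by $a$ shifts the power counting by one. In [GHS] the counterterms permitted by such a shift vanish by parity, and the limit is driven by a new noise. Here three new terms survive, and they make up the whole limit.

**Theorem 1.1.** *There is a constant $\gamma\in\mathbb R$ such that the following hold.*

1. *For every observable $F$, the limit $\langle F\rangle=\lim_{a\to0}\langle F\rangle_a$ exists and is smooth in $(\lambda,m^2)\in(0,\infty)\times\mathbb R$. There are polynomials $P_k$, depending on $F,\lambda,m^2$, such that for every $J\ge1$*
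$$
\langle F\rangle_a=\langle F\rangle+\sum_{1\le k<J}a^kP_k(\log a)+O(a^{J-1/2}).
$$
*The error, and the degrees and coefficients of the $P_k$, are bounded locally uniformly in $(\lambda,m^2)$ and uniformly over observables with given $R,r$.*

2. *The first correction is $P_1(\log a)=\mathcal D\langle F\rangle$, where*
$$
\mathcal D=-9\xi\lambda^2\partial_\lambda+\mu\,\partial_{m^2},\qquad 
\mu=\frac{45\,\xi}{8\pi^2}\lambda^3\log\frac1a+\gamma\lambda^3-3\xi\lambda m^2. \tag{1.2}
$$

3. *One has $\xi>0$, and for every $(\lambda,m^2)$ there is a bounded observable with $\partial_{m^2}\langle F\rangle\neq0$. Consequently, for every sufficiently large $R$, the total variation distance between the law of $(\hat\phi(p))_{|p|\le R}$ and its limit is of exact order $a\log(1/a)$ as $a\to0$.*

Taking $J=3$ and Taylor expanding in the parameters gives Symanzik's improvement.

**Corollary 1.2.** *If the lattice measure is formed with parameters $(\lambda+9\xi\lambda^2a,\ m^2-\mu a)$, then the expectation of any observable $F$ equals $\langle F\rangle+O(a^{2-\kappa})$ for every $\kappa>0$. Here $\langle F\rangle$ is the continuum value at $(\lambda,m^2)$.*

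*Remark 1.3.* The coupling is not assumed to be small, so by scaling the result holds on a torus of any fixed size. We claim no uniformity in the volume. Symanzik's theory also interprets each $P_k$ through insertions of local operators. We prove a description of this kind only for $k=1$.

### 1.1. Other Techniques

Perturbative renormalisation by a flow equation is due to Polchinski [Pol]. Convergence and improvement were obtained from it, order by order, in [KKS, Wie, Kel]. The idea of solving the flow to finite order and treating the remainder separately appears in [Du, GM]. Stochastic calculus in the scale parameter was applied to $\Phi^4_3$ in [BG]; see also [BBD].

The separation of small and large fields at each scale is classical [BCG+], and the large fields are usually the hard part. We avoid analysing them by using the infrared bound of [FSS], which we quote in the following form: for $N$ even and every real $h$ with $\int h=0$,
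$$
\big\langle e^{\int h\phi}\big\rangle_a\le \exp\Big(\frac12\sum_{p\ne0}\frac{|\hat h(p)|^2}{\omega_a(p)}\Big). \tag{1.3}
$$
The sum is over the dual lattice, and the bound holds whatever the value of the bare mass. We do not use any earlier construction of the continuum measure.

### 1.2. Strategy of Proof

In Section 2 we decompose the field into scales and solve the Polchinski equation as a formal series in $(\lambda,\rho)$. Each coefficient has an expansion in $a$ and $\log a$. In Section 3 we show that the leading part of the rescaled error solves the linearised continuum equation. We then identify it with $\mathcal D$ applied to the continuum solution.

Section 4 connects the formal series to the measure. By Itô's formula, the truncated series describes the field at frequency $t$ up to an arbitrarily large negative power of $t$, provided the field is of moderate size at all higher scales. The bound (1.3) guarantees this for the non-constant modes. The constant mode is handled by an induction over scales.

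In Section 5 we compare different lattice spacings at a frequency $t$ that is a small power of $1/a$. The expansion in $a$ is valid there, and the truncation error is still smaller than any prescribed power of $a$. We finish by removing the dependence on $t$.

### 1.3. Notations and Conventions

We write $\mathbb B_a=a^{-1}\mathbb B$, $\Lambda^*=2\pi\mathbb Z^3\cap\mathbb B_a$ and $\bar\phi=\hat\phi(0)$. Inner products and gradients $\nabla$ of functionals refer to $L^2(\Lambda)$ with the measure $\int$. Fourier multipliers are identified with their symbols. We set $H_n=\{p\in(\mathbb R^3)^n:\sum p_i=0\}$. Bounds in $C^\infty(H_n)$ are meant for every derivative on every compact set.

The spacing $a$ is always small, and all estimates are locally uniform in $(\lambda,m^2)$. A quantity is *negligible* if it is $O(a^M)$ for every $M$. We put $s_0=a^{-1/100}$ and $S=2/a$. We write $\mathsf L$ for a power of $\log(1/a)$ that may change from line to line. Thus $\mathsf L\lesssim s^\kappa$ for all $\kappa>0$ and $s\ge s_0$.

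## 2. Lifting the Measure to a Flow over Scales

Fix a smooth non-increasing $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define smooth $2\pi$-periodic functions by setting, for $k\in\mathbb B$,
$$
\chi_u(k)=\chi(|k|/u)\quad(0<u\le1),\qquad \chi_u(k)=u-1+(2-u)\chi(|k|)\quad(1\le u\le2).
$$
For $0<s\le S$ let $X_s(p)=\chi_{as}(ap)$ and $C_s=X_s/\omega_a$, with the convention $C_s(0)=1$. The function $\dot C_s=\partial_sC_s$ is non-negative, smooth and periodic. Within $\mathbb B_a$ it is supported in $\{|p|\asymp s\}$, and $|\partial_p^\alpha\dot C_s|\lesssim s^{-3-|\alpha|}$.

Under $\mathbb P$, let $(\phi_s)_{1\le s\le S}$ be a continuous centred Gaussian process in $\mathbb R^\Lambda$ with independent increments and covariance $C_s$. Its constant mode $\bar\phi$ does not depend on $s$. Define $\mathbb Q$ by
$$
d\mathbb Q\propto e^{-V(\phi_S)+\bar\phi^2/2}\,d\mathbb P.
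$$
Under $\mathbb Q$, the law of $\phi_S$ is the lattice measure. Gaussian regression gives
$$
\phi_s=X_s\phi_S+\eta_s, \tag{2.1}
$$
where the process $\eta$ is independent of $\phi_S$ under $\mathbb P$. Since the density depends only on $\phi_S$, this independence and the law of $\eta$ are the same under $\mathbb Q$. For $s\le1/a$, the fields $\phi_s$ and $\phi_S$ have the same Fourier modes in $\{|p|\le s\}$.

We describe polynomials in the field by their kernels. For $W\in C^\infty(H_n)$ put
$$
V[W](\phi_1,\dots,\phi_n)=\sum_{p_1,\dots,p_{n-1}\in\Lambda^*}W(p)\,\hat\phi_1(p_1)\cdots\hat\phi_n(p_n),
$$
and $V[W](\phi)=V[W](\phi,\dots,\phi)$. We call $W$ periodic if it is invariant under translations by $(2\pi a^{-1}\mathbb Z^3)^n\cap H_n$. For families $W=(W_n)_{n=2,4,\dots}$ of symmetric kernels, set
$$
(\mathcal L_sW)_n(p)=\binom{n+2}2\int_{\mathbb B_a}\dot C_s(k)\,W_{n+2}(p,k,-k)\frac{dk}{(2\pi)^3},
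$$
$$
\mathcal B_s(W,W')_n(p)=\frac12\sum_{n_1+n_2=n+2}n_1n_2\operatorname{Sym}\big[W_{n_1}(p_1,\dots,p_{n_1-1},-k)\,\dot C_s(k)\,W'_{n_2}(k,p_{n_1},\dots,p_n)\big].
$$
In the second formula $k=p_1+\dots+p_{n_1-1}$, and $\operatorname{Sym}$ averages over permutations of the momenta.

**Definition 2.1.** Let $\mathbf W=\sum_{i+j\ge1}\lambda^i\rho^jW^{ij}$ be the formal series, with $W^{ij}_n=0$ for $n>2i+2$, which solves
$$
\partial_s\mathbf W=-\mathcal L_s\mathbf W+\mathcal B_s(\mathbf W,\mathbf W) \tag{2.2}
$$
and agrees with (1.1) at $s=S$. That is, at $s=S$ we have $W_4^{10}=\frac14$, $W_2^{01}=\frac12$, $W_2^{10}=-\frac{3G}{2a}$, and all other components vanish.

The component with index $(n,i,j)$ has *order* $\ell=i+2j$ and *dimension*
$$
D=3-\frac n2-\ell\in\mathbb Z .
$$
We say that it is *preceded* by all components of lower order, and by those with the same $(i,j)$ and larger $n$. The right-hand side of (2.2) involves only preceding components. The solution is therefore obtained by successive integration, and its components are smooth, symmetric, periodic and even in $p$. The only components with $D\ge-1$ are the following.

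| $D$ | $(n,i,j)$ |
|---|---|
| $1$ | $(2,1,0)$ |
| $0$ | $(4,1,0),\ (2,0,1),\ (2,2,0)$ |
| $-1$ | $(4,2,0),\ (2,1,1),\ (2,3,0)$ |

Let $\mathcal A$ be the class of measurable maps $v:(0,2]\to C^\infty(H_n)$ for which there are polynomials $v_k$, with coefficients in $C^\infty(H_n)$, such that for every $M$
$$
v(u;\cdot)=\sum_{0\le k<M}u^kv_k(\log u;\cdot)+O(u^{M-1/2})\quad\text{in }C^\infty(H_n),\text{ uniformly in }u\in(0,2].
$$

**Proposition 2.2.** *There are $v^{ij}_n\in\mathcal A$, independent of $a$, such that $W_n^{ij}(s;p)=s^Dv^{ij}_n(as;p/s)$.*

*Proof.* We have $\dot C_s(p)=s^{-3}c(as;p/s)$ with $c$ independent of $a$. The stated scaling form thus follows from (2.2) and the terminal condition. To prove membership of $\mathcal A$ we may take $a=1$ and $s=u$.

For $q$ in a compact set and $u$ small, $c(u;q)=-|q|\chi'(|q|)/\omega_u(q)$. This is a smooth function of $(u^2,q)$, so $c\in\mathcal A$.

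Suppose the claim holds for all components preceding $(n,i,j)$. Substituting $k=uq'$ in $\mathcal L_u$ turns (2.2) into
$$
\partial_uW^{ij}_n(u;p)=u^{D-1}f(u;p/u).
$$
Here $f$ is a sum of products of elements of $\mathcal A$, and of the integral of such a product over $q'$. The range of $q'$ is bounded, and can be taken to be $\{|q'|\le2\}$ when $u\le1$. Hence $f\in\mathcal A$.

If $D\le0$, then
$$
v^{ij}_n(u;q)=u^{-D}W^{ij}_n(2)-u^{-D}\int_u^2\sigma^{D-1}f(\sigma;uq/\sigma)\,d\sigma,
$$
which belongs to $\mathcal A$ by Lemma A.1. In the one remaining case, the choice of $G$ gives
$$
W_2^{10}(u)=-\frac32\int_{\mathbb B}\frac{\chi_u(k)}{\omega(k)}\frac{dk}{(2\pi)^3}.
$$
This is independent of $p$ and tends to $0$ with $u$. Thus $v_2^{10}(u)=u^{-1}\int_0^uf(\sigma)\,d\sigma\in\mathcal A$. ∎

The next lemma turns bounds on kernels into bounds on polynomials.

**Lemma 2.3.** *Let $1\le s\le S$ and $W(p)=g(p/s)$. Assume that $W$ is periodic or that $as\le1/2$. If $\hat\phi_1,\dots,\hat\phi_{n-1}$ are supported in $\operatorname{supp}X_s$, then*
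$$
|V[W](\phi_1,\dots,\phi_n)|\lesssim\|g\|\,\|\phi_1\|_\infty\cdots\|\phi_{n-1}\|_\infty\|\phi_n\|_{L^1},
$$
*where $\|g\|$ is the $C^{3n}$ norm on a ball whose radius depends only on $n$.*

*Proof.* If $as\le1/2$, multiply $W$ by $\prod_{i<n}\chi(|p_i|/2s)$, which does not change the form. In either case we now have a smooth periodic function of $(p_1,\dots,p_{n-1})\in\mathbb B_a^{n-1}$. It is supported where all $|p_i|\lesssim s$, and its derivatives of order $h\le3n$ are $O(\|g\|s^{-h})$.

Its inverse Fourier transform $\mathcal K$ on $(a\mathbb Z^3)^{n-1}$ therefore satisfies $|\mathcal K(y)|\lesssim\|g\|s^{3(n-1)}(1+s|y|)^{-3n}$. Since $as\le2$, we get $a^{3(n-1)}\sum_y|\mathcal K(y)|\lesssim\|g\|$. The claim follows, because the form equals
$$
a^{3(n-1)}\sum_y\mathcal K(y)\int\phi_1(x-y_1)\cdots\phi_{n-1}(x-y_{n-1})\phi_n(x). \qquad\blacksquare
$$

The same argument shows that $\dot C_s$ has norm $O(s^{-3})$ on $L^\infty(\Lambda)$.

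## 3. The Equation for the Rescaled Error

At fixed $s$, Proposition 2.2 gives a componentwise asymptotic expansion $\mathbf W\sim\sum_ka^k\mathbf W_k$. Writing $L=\log a$, the components of $\mathbf W_k$ are
$$
s^{D+k}\,v^{ij}_{n,k}(L+\log s;\,p/s). \tag{3.1}
$$
The coefficients of $a^kL^h$ in such an expansion are unique, so we may treat $L$ as an independent variable.

Let $\mathcal L^0_s$ and $\mathcal B^0_s$ be defined as before, with $\dot C^0_s(p)=\partial_s\chi(|p|/s)/|p|^2$ in place of $\dot C_s$ and $\mathbb R^3$ in place of $\mathbb B_a$. On compact sets of $(s,p)$ we have $\dot C_s-\dot C_s^0=O(a^2)$ with all derivatives. Integrate (2.2) between two fixed scales and compare coefficients. This shows that $\mathbf W_0$ solves the continuum version of (2.2).

The rescaled error $\mathbf E^a=a^{-1}(\mathbf W-\mathbf W_0)$ then satisfies, componentwise on compact sets,
$$
\partial_s\mathbf E^a=-\mathcal L^0_s\mathbf E^a+\mathcal B_s^0(\mathbf W+\mathbf W_0,\mathbf E^a)+O(a\mathsf L).
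$$
Its leading part $\mathbf W_1$ therefore solves the linear equation
$$
\partial_s\mathbf E=-\mathcal L^0_s\mathbf E+2\mathcal B^0_s(\mathbf W_0,\mathbf E). \tag{3.2}
$$
So do $\partial_L\mathbf W_0$, $\partial_\lambda\mathbf W_0$, $\partial_\rho\mathbf W_0$ and their multiples by polynomials in $(\lambda,\rho)$.

Say that a solution of (3.2) has *weight* $k$ if its components vanish for $n>2i+2$ and otherwise have the form $s^{D+k}e(\log s;p/s)$, where $e$ is a polynomial with smooth even coefficients. By (3.1):

- $\partial_L\mathbf W_0$ and $\lambda^2\partial_\rho\mathbf W_0$ have weight $0$;
- $\mathbf W_1$, $\lambda^2\partial_\lambda\mathbf W_0$, $\lambda\rho\,\partial_\rho\mathbf W_0$ and $\lambda^3\partial_\rho\mathbf W_0$ have weight $1$.

Call a non-zero component *minimal* if all components preceding it vanish. Every non-zero component is minimal or is preceded by a minimal one.

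**Lemma 3.1.** *For a minimal component of a solution of weight $k$, the number $D+k$ is even and non-negative. The component is a homogeneous polynomial of degree $D+k$ in $p$, independent of $s$.*

*Proof.* By (3.2) the component $E$ does not depend on $s$. If $|\alpha|>D+k$, then $\partial^\alpha E(p)=s^{D+k-|\alpha|}\partial^\alpha e(\log s;p/s)$ tends to $0$ as $s\to\infty$, so it vanishes. If $|\alpha|<D+k$, letting $s\to0$ shows that $\partial^\alpha E(0)=0$. Finally, $E$ is even and non-zero. ∎

**Proposition 3.2.** *Substitute $\rho=m^2-b\lambda^2L$. Then $\mathbf W_0$ does not depend on $L$, and there is $\gamma\in\mathbb R$ such that $\mathbf W_1=\mathcal D\mathbf W_0$, with $\mathcal D$ as in (1.2).*

*Proof.* We first work in the variables $(\lambda,\rho,L)$. The components $W_4^{10}=\frac14$ and $W_2^{01}=\frac12$ are constant. By Lemma B.1, at $q=0$,
$$
v^{20}_{2,0}=\frac b2\log u+\text{const},\qquad v^{20}_{4,1}=-\frac94\xi,\qquad v^{11}_{2,1}=-\frac32\xi. \tag{3.3}
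$$

The series $\partial_L\mathbf W_0-b\lambda^2\partial_\rho\mathbf W_0$ has weight $0$. By Lemma 3.1, a minimal component would be a non-zero constant with $D=0$. By (3.3), all three components with $D=0$ vanish at $p=0$. The series is therefore zero, so $\mathbf W_0$ depends on $(\rho,L)$ only through $m^2=\rho+b\lambda^2L$.

Next consider the solution of weight $1$ given by
$$
\mathbf E=\mathbf W_1+\big(9\xi\lambda^2\partial_\lambda+3\xi\lambda\rho\,\partial_\rho-\gamma\lambda^3\partial_\rho\big)\mathbf W_0 .
$$
A minimal component has $D=\pm1$. It cannot be $(2,1,0)$, which is independent of $p$ and so is not homogeneous of degree $2$. It cannot be $(4,2,0)$ or $(2,1,1)$, which vanish at $p=0$ by (3.3). Only $(2,3,0)$ remains.

It follows that all components preceding $(2,3,0)$ vanish, and that $E_2^{30}$ is constant in $(s,p)$. At $p=0$ it is a polynomial in $L+\log s$, so it is also independent of $L$. The number $\gamma$ enters it through the summand $-\gamma/2$. We choose $\gamma$ so that $E_2^{30}=0$. Then there is no minimal component, and $\mathbf E=0$.

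In the variables $(\lambda,m^2)$, the operators $\partial_\lambda$ and $\partial_\rho$ become $\partial_\lambda+2b\lambda L\,\partial_{m^2}$ and $\partial_{m^2}$. Hence
$$
\mathbf W_1=\Big(-9\xi\lambda^2\partial_\lambda+\big(-15\xi b\lambda^3L-3\xi\lambda m^2+\gamma\lambda^3\big)\partial_{m^2}\Big)\mathbf W_0,
$$
which is the claim. ∎

The substitution preserves the order if $m^2$ is given order $2$, and $\mathcal D$ raises the order by one.

## 4. Uniform Bounds and the Law of the Low Frequencies

For $K\ge6$ define the truncated effective potential
$$
V_s=\sum_{\ell=1}^KV_s^{(\ell)},\qquad V^{(\ell)}_s=\sum_{i+2j=\ell}\lambda^i\rho^j\sum_nV[W^{ij}_n(s)],
$$
so that $V_S=V$. Call $\phi$ *small at scale $s$* if $\hat\phi$ is supported in $\operatorname{supp}X_s$ and $\|\phi\|_\infty\le4s^{2/3}$. For such $\phi$ and $s\in[s_0,S]$, Proposition 2.2, Lemma 2.3 and the inequality $n\le2\ell+2$ give
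$$
|V_s^{(\ell)}(\phi)|\lesssim\mathsf L\,s^{(10-2\ell)/3},\qquad\|\nabla V_s^{(\ell)}(\phi)\|_\infty\lesssim\mathsf L\,s^{(8-2\ell)/3}. \tag{4.1}
$$

We first control the non-constant part of the field.

**Lemma 4.1.** *For every $\kappa>0$, the event that $\|\phi_s-\bar\phi\|_\infty>s^{1/2+\kappa}$ for some $s\in[s_0,S]$ has negligible probability under both $\mathbb P$ and $\mathbb Q$.*

*Proof.* Let $\psi=\phi_S-\bar\phi$. The multipliers $X_s$ and $s\partial_sX_s$ are bounded and supported in $\{|p|\lesssim s\}$, and $\sum_{0<|p|\lesssim s}\omega_a(p)^{-1}\lesssim s$. By (1.3), every $L^q(\mathbb Q)$ norm of $X_s\psi(x)$ and of $s\partial_sX_s\psi(x)$ is $O(s^{1/2})$. Integrating in $s$, every $L^q(\mathbb Q)$ norm of $\sup_{t\le s\le2t\wedge S}|X_s\psi(x)|$ is $O(t^{1/2})$.

The same bound holds under $\mathbb P$. Under $\mathbb P$ it also holds for $\phi_s(x)-\bar\phi$, by Doob's inequality. By (2.1) it holds for $\eta_s(x)$, and hence for $\phi_s(x)-\bar\phi$ under $\mathbb Q$. Now apply Markov's inequality with $q$ large, and sum over the $a^{-3}$ sites and the dyadic values of $t\ge s_0/2$. ∎

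For $t\in[s_0,1/a]$ define the event
$$
\Omega_t=\big\{\|\phi_t\|_\infty\le t^{2/3}\text{ and }\|\phi_s\|_\infty<4s^{2/3}\text{ for all }s\in[t,S]\big\}.
$$

**Proposition 4.2.** *There is a number $Z>0$, independent of $\phi$, such that uniformly in $t\in[s_0,1/a]$ and $\phi$,*
$$
\mathbb Q(\phi_t\in d\phi,\ \Omega_t)=\frac{1+O(t^{3-2K/3})}Z\,\mathbf 1_{\|\phi\|_\infty\le t^{2/3}}\,e^{-V_t(\phi)+\bar\phi^2/2}\,\mathbb P(\phi_t\in d\phi).
$$

*Proof.* Let $\mathcal R_s$ be the polynomial
$$
\partial_sV_s+\tfrac12\operatorname{tr}(\dot C_s\nabla^2V_s)-\tfrac12\langle\nabla V_s,\dot C_s\nabla V_s\rangle
$$
with its constant term removed. By (2.2) it consists of two kinds of terms, which we bound on fields that are small at scale $s$.

The first kind are the terms $-\frac12\langle\nabla V_s^{(\ell)},\dot C_s\nabla V_s^{(\ell')}\rangle$ with $\ell+\ell'>K$. By (4.1) they are $O(\mathsf L\,s^{(5-2K)/3})$.

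The second kind arise because the trace is a sum over $k\in\Lambda^*$, while $\mathcal L_s$ contains an integral. By Poisson summation, the difference is the sum over $x\in\mathbb Z^3\setminus\{0\}$ of the inverse Fourier transform of $k\mapsto\dot C_s(k)W^{ij}_{n+2}(s;p,k,-k)$. This function is periodic and smooth on scale $s$, so each integration by parts gains a factor $(s|x|)^{-1}$. The same is true of its derivatives in $p$. By Lemma 2.3 these terms are $O(s^{-M})$ for every $M$.

Consequently $\int_t^S|\mathcal R_s(\phi_s)|\,ds\lesssim t^{3-2K/3}$ on $\Omega_t$. Let $\tau$ be the first $s\ge t$ with $\|\phi_s\|_\infty\ge4s^{2/3}$, or $S$ if there is none, and put
$$
\mathcal E=\exp\Big(-\int_t^\tau\langle\nabla V_s(\phi_s),d\phi_s\rangle-\frac12\int_t^\tau\langle\nabla V_s,\dot C_s\nabla V_s\rangle(\phi_s)\,ds\Big).
$$
By Itô's formula there is a deterministic $c>0$ such that, on $\Omega_t$,
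$$
e^{-V(\phi_S)}=c\,e^{-V_t(\phi_t)}\,\mathcal E\,\big(1+O(t^{3-2K/3})\big).
$$

It remains to show that $\mathbb E_{\mathbb P}[\mathcal E\mathbf 1_{\Omega_t}\mid\phi_t]$ differs negligibly from $1$ when $\|\phi_t\|_\infty\le t^{2/3}$. The integrand in $\mathcal E$ is bounded, so Girsanov's theorem applies. Under $\mathcal E\,d\mathbb P$, conditionally on $\phi_t$,
$$
\phi_s=\phi_t-\int_t^{s\wedge\tau}\dot C_\sigma\nabla V_\sigma(\phi_\sigma)\,d\sigma+\zeta_s,
$$
where $(\zeta_s)$ has the law of $(\phi_s-\phi_t)$ under $\mathbb P$. By (4.1) the drift is $O(\mathsf L/\sigma)$ in $L^\infty$, so its integral is at most $t^{2/3}$. By Lemma 4.1, $\|\zeta_s\|_\infty\le s^{2/3}$ for all $s$, outside an event of negligible probability. In that case $\|\phi_s\|_\infty\le3s^{2/3}$ throughout, and $\Omega_t$ occurs. ∎

The infrared bound gives no information about $\bar\phi$. Proposition 4.2 allows us to improve a crude bound on it step by step.

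**Lemma 4.3.** *Every $L^q(\mathbb Q)$ norm of $\bar\phi$ is $O(1/a)$, and $\mathbb Q(|\bar\phi|>s_0^{3/5})$ is negligible. In particular, $\mathbb Q(\Omega_t^c)$ is negligible uniformly in $t\in[s_0,1/a]$.*

*Proof.* Suppose that $x$ has density proportional to $e^{-U}$ on an interval containing $0$, and that $U'(x)\operatorname{sgn}x\ge1$ for $|x|\ge x_0$. Translating the two tails towards the origin gives
$$
\operatorname{Prob}(|x|>x_0+y)\le e^{-y},\qquad y\ge0. \tag{4.2}
$$

Given $\psi=\phi_S-\bar\phi$, the constant mode has such a density, with
$$
U'(x)=\lambda\int(x+\psi)^3+(\rho-3\lambda G/a)x .
$$
So (4.2) applies with $x_0=C(\|\psi\|_\infty+a^{-1/2})$. By (1.3) and a sum over sites, every $L^q(\mathbb Q)$ norm of $\|\psi\|_\infty$ is $O(a^{-1/2-\kappa})$. This proves the moment bound. It also shows that $\mathbb Q(|\bar\phi|>t^{3/5})$ is negligible for $t=1/a$.

Suppose now that $\mathbb Q(|\bar\phi|>t^{3/5})$ is negligible for some $t=a^{-\delta}$ with $\delta\in[\frac1{100},1]$. By Lemma 4.1, $\mathbb Q(\Omega_t^c)$ is negligible. Consider the probability measure proportional to
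$$
\mathbf 1_{\|\phi\|_\infty\le t^{2/3}}\,e^{-V_t(\phi)+\bar\phi^2/2}\,\mathbb P(\phi_t\in d\phi)
$$
with $K=6$, and condition on a non-constant part $\psi$ with $\|\psi\|_\infty\le t^{0.52}$. The constant mode then has density proportional to $e^{-V_t(x+\psi)}$ on an interval containing $0$. By (4.1) and the bound $W^{10}_2=O(t)$,
$$
\partial_xV_t(x+\psi)=\lambda\int(x+\psi)^3+O(t|x|)+O(\mathsf L\,t^{4/3}).
$$
Hence (4.2) applies with $x_0=t^{0.53}$. Proposition 4.2 now gives
$$
\mathbb Q(|\bar\phi|>t^{0.54})\le\mathbb Q(\Omega_t^c)+\mathbb Q(\|\phi_t-\bar\phi\|_\infty>t^{0.52})+2e^{-t^{0.53}},
$$
which is negligible. This is our hypothesis with $t$ replaced by $t^{9/10}$. After finitely many steps we reach $\delta\le\frac1{100}$. ∎

## 5. Proof of Theorem 1.1

In this section $s_0\le t\le a^{-1/16}$, and we view $\phi_t$ as a trigonometric polynomial on $(\mathbb R/\mathbb Z)^3$. Let $A_t$ be the set of real trigonometric polynomials such that
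$$
|\bar\phi|\le\tfrac12t^{2/3},\qquad\sup|\phi-\bar\phi|\le\tfrac12t^{2/3},\qquad|\hat\phi(p)|^2\le t\,\chi(|p|/t)\ \text{ for all }p\ne0 .
$$
This set does not depend on $a$, and $\mathbb Q(\phi_t\notin A_t)$ is negligible. Indeed, the first two conditions follow from Lemmas 4.3 and 4.1, since by Bernstein's inequality the supremum is at most twice the maximum over $\Lambda$. For the third, (1.3) and (2.1) show that $\hat\phi_t(p)/\chi(|p|/t)^{1/2}$ has bounded moments whenever the denominator is non-zero.

Take the product of Lebesgue measure for $\bar\phi$ and the centred Gaussian measure with covariance $\chi(|p|/t)/|p|^2$ for the other modes. Let $\pi_t$ be its restriction to $A_t$. By Proposition 4.2 and Lemma 4.3, for $|g|\le1$,
$$
\mathbb E_{\mathbb Q}\,g(\phi_t)=\frac{\int g\,e^{-U}d\pi_t}{\int e^{-U}d\pi_t}+O(t^{3-2K/3}),\qquad 
U=V_t+\frac12\sum_{p}\frac{\omega_a(p)-|p|^2}{\chi(|p|/t)}|\hat\phi(p)|^2, \tag{5.1}
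$$
where the sum is over those $p$ with $\chi(|p|/t)>0$.

Since $at$ is small, a sum of at most $2K+2$ momenta of size at most $2t$ vanishes modulo $2\pi/a$ only if it vanishes. So on $A_t$, the polynomial $V_t$ depends on $a$ only through $\rho$ and the kernels. Expand these by Proposition 2.2, and $\omega_a$ by Taylor's formula.

By Lemma 2.3, exactly as in (4.1), the coefficient of $a^k$ in $V_t$ is $O(t^{k+3})$. In the last term of $U$ it is $O(t^{k+6})$, and it vanishes for $k\le1$. The remainders obey the corresponding bounds. Thus for every $M$, uniformly on $A_t$,
$$
U=\sum_{k<M}a^kU_{k,t}+O\big((at^8)^M\big),\qquad|U_{k,t}|\lesssim t^{8k}\quad(k\ge1). \tag{5.2}
$$
Here $U_{k,t}$ is a polynomial in $\log a$ whose coefficients do not depend on $a$ and whose degree is bounded in terms of $k$ and $K$. It is important that the powers of $t$ in (5.2) do not depend on $K$.

By Proposition 3.2, $U_{0,t}$ does not depend on $\log a$. Moreover, coefficientwise in $\log a$,
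$$
U_{1,t}=\mathcal DU_{0,t}+O(t^{4-2K/3}), \tag{5.3}
$$
the error being $\mathcal D$ applied to the part of order $K$. All derivatives of $U_{0,t}$ in $(\lambda,m^2)$ are $O(t^3)$. We write $\mathbb E_t$ and $\operatorname{Cov}_t$ for the expectation and covariance under the probability measure proportional to $e^{-U_{0,t}}\pi_t$.

**Lemma 5.1.** *Let $J\ge1$ and $K=150J+6$. For $|g|\le1$ and $s_0\le t\le a^{-1/16}$,*
$$
\mathbb E_{\mathbb Q}\,g(\phi_t)=\sum_{k<2J}a^kP_{k,t}(\log a)+O(a^J).
$$
*The polynomials $P_{k,t}$ do not depend on $a$, have degree bounded in terms of $J$, and satisfy $|P_{k,t}(\log a)|\lesssim t^{8k}$. One has*
$$
P_{0,t}=\mathbb E_tg,\qquad P_{1,t}=-\operatorname{Cov}_t(g,U_{1,t}).
$$
*The derivatives of $\mathbb E_tg$ of order $h$ in $(\lambda,m^2)$ are $O(t^{3h})$.*

*Proof.* The error in (5.1) is $O(a^J)$, and $at^8\le a^{1/2}$. Insert (5.2) with $M=2J$ into (5.1), and expand $e^{-(U-U_{0,t})}$ and the quotient. The last assertion follows by differentiating under the integral. ∎

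*Proof of Theorem 1.1.* We proceed in three steps.

*Step 1: existence of the expansion.* Let $F$ be an observable and let $t\ge R$, so that $F(\phi_S)=F(\phi_t)$. By (1.3), Lemma 4.3 and the Cauchy–Schwarz inequality, the event $\{\phi_t\notin A_t\}$ contributes negligibly to $\langle F\rangle_a$. Apply Lemma 5.1 to $(1+t)^{-r}F\mathbf 1_{A_t}$, with $J+r$ in place of $J$. This gives
$$
\langle F\rangle_a=\Pi_t(a)+O(a^J),\qquad\max(R,s_0)\le t\le a^{-1/16}. \tag{5.4}
$$
Here $\Pi_t$ lies in the span of the functions $a^k\log^ha$ with $k<M$ and $h\le H$, for some fixed $M$ and $H$.

Put $a_j=2^{-j}$, $t_j=2^{j/20}$ and $d=M(H+1)$. For large $j$, (5.4) holds with both $t=t_j$ and $t=t_{j+1}$ at each of the points $a=2^{-i}a_j$, $0\le i<d$. The sequences $i\mapsto2^{-ik}i^h$ form a basis of solutions of a linear recurrence of order $d$. A combination of them is thus determined by its first $d$ values.

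Hence $\Pi_{t_{j+1}}-\Pi_{t_j}$, written in the variable $a/a_j$, has coefficients $O(a_j^J)$. Returning to the variable $a$,
$$
\text{the coefficient of }a^k\log^ha\text{ in }\Pi_{t_{j+1}}-\Pi_{t_j}\text{ is }O(j^Ha_j^{J-k}). \tag{5.5}
$$
For $k<J$, the coefficients of $\Pi_{t_j}$ therefore converge, with error $O(j^Ha_j^{J-k})$. For $k\ge J$ they are $O(j^{H+1}a_j^{J-k})$.

Given $a$, choose $j$ with $a_{j+1}\le a\le a_j$. Then (5.4) yields
$$
\langle F\rangle_a=\sum_{k<J}a^kP_k(\log a)+O\big(a^J|\log a|^{H+1}\big),\qquad P_0=\lim_{j\to\infty}\mathbb E_{t_j}F=:\langle F\rangle .
$$
By uniqueness of asymptotic expansions, the $P_k$ do not depend on $J$. All bounds have the uniformity claimed in the theorem. If $|F|\le1$, the constant in (5.5) is also independent of $R$, as long as $t_j\ge R$.

*Step 2: smoothness and the first correction.* View $\mathbb E_{t_{j+1}}F-\mathbb E_{t_j}F$ as a function of $(\lambda,m^2)$ on a compact rectangle. It is $O(t_j^{-20(J-1)})$ in $C^0$ by (5.5), and $O(t_j^{r+6h})$ in $C^{2h}$ by Lemma 5.1. By interpolation,
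$$
\|\mathbb E_{t_{j+1}}F-\mathbb E_{t_j}F\|_{C^h}\lesssim t_j^{\,r/2+3h-10(J-1)}. \tag{5.6}
$$
For $J$ large this is summable. Since $h$ is arbitrary, $\langle F\rangle$ is smooth, which completes the proof of (1).

Differentiating under the integral gives $\mathcal D\,\mathbb E_tF=-\operatorname{Cov}_t(F,\mathcal DU_{0,t})$. By Lemma 5.1 and (5.3), the coefficient of $a$ in $\Pi_t$ is thus $\mathcal D\,\mathbb E_tF+O(t^{r+4-2K/3})$. Letting $t=t_j\to\infty$ and using (5.6) proves (2).

*Step 3: sharpness.* The inequality $\xi>0$ is Lemma B.2. Fix the parameters, take $J=3$, let $t=t_j$ be large and set $Y=\partial_{m^2}U_{0,t}$. We first show that $Y$ is not too concentrated under $\mathbb E_t$.

The polynomial $Y$ equals $\frac12\int\phi^2$ plus terms coming from components with $\ell\ge3$ and at least one factor $\rho$. Such components have $n\le2\ell-2$. By Lemma 2.3, their second derivatives in $\bar\phi$ are bounded on $A_t$, up to logarithms, by $t^{D+2(n-2)/3}\le t^{-2/3}$. Hence $\partial_{\bar\phi}^2Y\ge\frac12$.

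Given the other modes, $\bar\phi$ has a density on an interval of length $t^{2/3}$. By (4.1) the logarithm of this density has Lipschitz constant $O(t^3)$, so the density is $O(t^3)$. By convexity, for every $c$ the set of $\bar\phi$ with $|Y-c|\le t^{-7}$ has length $O(t^{-7/2})$. Its probability therefore tends to zero, and
$$
\mathbb E_t|Y-\mathbb E_tY|\ge\tfrac12t^{-7}.
$$

Let $g=\operatorname{sgn}(Y-\mathbb E_tY)\mathbf 1_{A_t}$, and keep this function fixed when the parameters vary. At the given parameters,
$$
\partial_{m^2}\mathbb E_tg=-\operatorname{Cov}_t(g,Y)\le-\tfrac12t^{-7}. \tag{5.7}
$$
Take $a=t^{-100}=2^{-5j}$ and define $F(\phi)=\mathbb E\,g(X_t\phi+\eta_t)$, with $\eta_t$ as in (2.1) for this value of $a$. Then $F$ is an observable with $R=2t=t_{j+20}$ and $|F|\le1$. For this $a$ and all parameter values, $\langle F\rangle_a=\mathbb E_{\mathbb Q}g(\phi_t)$.

Applying Lemma 5.1 at the scales $t$ and $2t$ gives
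$$
\mathbb E_{2t}F-\mathbb E_tg=O(at^8)=O(t^{-92}),
$$
locally uniformly in the parameters. The left-hand side is $O(t^6)$ in $C^2$, so its first derivatives are $O(t^{-43})$. By (5.6), the first derivatives of $\langle F\rangle-\mathbb E_{2t}F$ are $O(t^{-17})$. None of these constants depend on $t$. Together with (5.7), this shows that $\partial_{m^2}\langle F\rangle<0$ once $t$ is large enough.

Now fix such a $t$, and hence $F$, and let $a\to0$. By (1) and (2),
$$
\frac{\langle F\rangle_a-\langle F\rangle}{a\log(1/a)}\longrightarrow\frac{45\,\xi}{8\pi^2}\lambda^3\,\partial_{m^2}\langle F\rangle\ne0 .
$$
This gives the lower bound on the total variation distance for every $R\ge2t$. The upper bound follows from (1) and (2), which hold uniformly over $|F|\le1$. ∎

## Appendix A. On Integrals with Two Scales

The following is an elementary case of the singular asymptotics lemma of Brüning and Seeley [BS]. We include a proof.

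**Lemma A.1.** *If $f\in\mathcal A$ and $D\le0$ is an integer, then $u^{-D}\int_u^2\sigma^{D-1}f(\sigma;uq/\sigma)\,d\sigma$ belongs to $\mathcal A$.*

*Proof.* Fix $M>-D$. Write $f$ as a sum of terms $\sigma^k\log^h\!\sigma\,g(q)$ with $k<M$, plus a remainder of size $O(\sigma^{M-1/2})$. Split each of these into its Taylor polynomial in $q$ of degree less than $M+D$ and a Taylor remainder. Any such Taylor remainder $\tilde g$ satisfies $\tilde g(q/y)=O(y^{-M-D})$ in $C^\infty$, for $y\ge1$. This leaves four kinds of terms.

(i) A term $\sigma^k\log^h\!\sigma\,q^\alpha$ can be integrated explicitly. The result is $q^\alpha$ times a combination of $u^{|\alpha|-D}$ and the functions $u^k\log^{h'}u$.

(ii) A term $e(\sigma)q^\alpha$ with $e=O(\sigma^{M-1/2})$ and $|\alpha|<M+D$ contributes
$$
q^\alpha u^{|\alpha|-D}\int_0^2\sigma^{D-1-|\alpha|}e(\sigma)\,d\sigma+O(u^{M-1/2}),
$$
and the integral converges.

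(iii) A term $\sigma^k\log^h\!\sigma\,\tilde g(q)$ contributes, after the substitution $\sigma=uy$,
$$
u^k\int_1^{2/u}y^{k+D-1}\log^h(uy)\,\tilde g(q/y)\,dy .
$$
Extending the integral to $\infty$ changes this by $O(u^M)$. What results is $u^k$ times a polynomial in $\log u$ with smooth coefficients.

(iv) The remaining term contributes at most a constant times
$$
u^{-D}\int_u^2\sigma^{D+M-3/2}(u/\sigma)^{M+D}\,d\sigma\lesssim u^{M-1/2}.
$$

All these bounds hold in $C^\infty$, and $M$ can be taken arbitrarily large. ∎

## Appendix B. Some Lattice Integrals

**Lemma B.1.** *There is a constant $c$ such that, as $u\to0$,*
$$
v_4^{20}(u;0)=-\tfrac94(c+\xi u)+o(u),\quad v_2^{11}(u;0)=-\tfrac32(c+\xi u)+o(u),\quad v_2^{20}(u;0)=\tfrac b2\log u+O(1).
$$

*Proof.* Take $a=1$. Let $\Gamma$ be the function on $\mathbb Z^3$ with Fourier transform $(1-\chi_u)/\omega$. Put
$$
T=\int_{\mathbb B}\frac{\chi_u}{\omega}\frac{dk}{(2\pi)^3}=O(u),\qquad\rho'=\rho-3\lambda T,\qquad I_h=\sum_x\Gamma(x)^h .
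$$
Equation (2.2) generates the cumulant expansion of $-\log\mathbb E\,e^{-V(\phi+\zeta)}$, where $\zeta$ is Gaussian with covariance $\Gamma$. The terms with $i+j=2$ are thus the kernels of $-\frac12\operatorname{Var}V(\phi+\zeta)$. By Wick's theorem, and up to a constant, this is
$$
-\tfrac12\langle\lambda\phi^3+\rho'\phi,\Gamma*(\lambda\phi^3+\rho'\phi)\rangle-\tfrac14\langle3\lambda\phi^2+\rho',\Gamma^2*(3\lambda\phi^2+\rho')\rangle-3\lambda^2\langle\phi,\Gamma^3*\phi\rangle .
$$
Since $I_1=0$, at zero momentum we obtain
$$
W_4^{20}=-\tfrac94I_2,\qquad W_2^{11}=-\tfrac32I_2,\qquad W_2^{20}=\tfrac92TI_2-3I_3 .
$$

The integrand defining $\xi$ is integrable, being $O(|k|^{-2})$ at the origin. By Parseval's identity and dominated convergence,
$$
I_2=\int_{\mathbb R^3}\frac{(1-\chi(|k|/u))^2}{|k|^4}\frac{dk}{(2\pi)^3}+\xi+o(1)=\frac cu+\xi+o(1).
$$

The Green function of $-\Delta_1$ on $\mathbb Z^3$ equals $(4\pi|x|)^{-1}+O(|x|^{-3})$ [LL, Theorem 4.3.1], and it differs from $\Gamma$ by at most $T$. For $|x|\ge1/u$, the symbol bounds on $\dot C_\sigma$ give
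$$
|\Gamma(x)|\lesssim\int_u^2(\sigma|x|)^{-4}d\sigma\lesssim u^{-3}|x|^{-4}.
$$
Splitting the sum at $|x|=1/u$, we find $I_3=(16\pi^2)^{-1}\log(1/u)+O(1)$. The claim follows from $v=u^{-D}W$. ∎

**Lemma B.2.** *The constant $\xi$ is strictly positive.*

*Proof.* On $\mathbb B$, convexity gives $\omega^{-2}-|k|^{-4}\ge2(|k|^2-\omega)/|k|^6\ge0$. Moreover
$$
|k|^2-\omega(k)\ge\sum_i\Big(\frac{k_i^4}{12}-\frac{k_i^6}{360}\Big).
$$
The averages of $\sum\theta_i^4$ and $\sum\theta_i^6$ over the unit sphere are $\frac35$ and $\frac37$. Keeping only the ball of radius $\pi$, we get
$$
\int_{\mathbb B}(\omega^{-2}-|k|^{-4})\,dk\ge8\pi\Big(\frac\pi{20}-\frac{\pi^3}{2520}\Big)>3.6 .
$$
On the other hand, polar coordinates and Jensen's inequality give
$$
\int_{\mathbb R^3\setminus\mathbb B}|k|^{-4}dk=\frac1\pi\int_{S^2}\max_i|\theta_i|\,d\theta\le4\Big(\frac35\Big)^{1/4}<3.6 . \qquad\blacksquare
$$
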